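\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[british]{babel}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{propC}{Proposition C}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\def\Cx{\mathbb{C}}
\def\Chat{\widehat{\mathbb{C}}}
\def\DD{\mathbb{D}}
\def\HH{\mathbb{H}}
\def\RR{\mathbb{R}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\renewcommand{\setminus}{\smallsetminus}

\title[An attracting basin with boundary of dimension one]{An attracting basin of an entire function\\ with boundary of dimension one}
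\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a transcendental entire function with an attracting fixed point whose immediate basin has a boundary of Hausdorff dimension one. This answers in the negative a question from Hayman's list, for which only positive partial results were available. In fact, the boundary can be made null for the Hausdorff measure of any prescribed gauge $h(t)=o(t)$, which is best possible.

The construction rests on the boundary behaviour of uniformising maps, and it applies as well to infinitely connected basins of meromorphic functions.
\end{abstract}
\maketitle

\section{Introduction}

Let $U$ be an invariant Fatou component of a holomorphic map, and let $\pi\colon\DD\to U$ be a universal covering. Much of what is known about $\partial U$ has been read off from the behaviour of $\pi$ near the unit circle. Accesses and prime ends describe its topology \cite{BFJK17,JF23}. Ferreira and Jov\'e extended these tools to multiply connected domains with dynamics in view \cite{FJ24}, and applied them to Fatou components in \cite{FJ25}. The fluctuations of $\log|\pi'|$, in turn, govern the size of $\partial U$. They lead to a well-known dichotomy for a simply connected attracting basin of a rational map: either its boundary is an analytic curve or arc, or it has Hausdorff dimension greater than one \cite{PUZ89,Zdu90,Prz06}. See also \cite{GX26} for recent work on connected Julia sets.

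However, for a transcendental entire function the basin may be unbounded and the map may have infinite degree on it, so these arguments do not apply directly. Since the boundary is then never a smooth curve, one expects the second alternative to hold in all cases. This is a question from Hayman's list of problems \cite{HL19}; see the introduction of \cite{BKMPZ25}.

\begin{question}
Let $U$ be an immediate attracting basin of a transcendental entire function. Must $\partial U$ have Hausdorff dimension greater than one?
\end{question}

On the one hand, there is considerable evidence for a positive answer. Bara\'nski, Karpi\'nska and Zdunik obtained it for exponential maps \cite{BKZ10}. Together with Mart\'i-Pete and Pardo-Sim\'on \cite{BKMPZ25}, they obtained it for every bounded basin. They also treated the Eremenko--Lyubich class, when the return map has infinite degree on $U$ and its singular values in $U$ are compactly contained in $U$. Upper bounds for the dimension appear in \cite{BD24}.

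On the other hand, Bishop \cite{Bis18} constructed a transcendental entire function whose Julia set has dimension one. His example relies on multiply connected wandering domains. In their presence every Fatou component is bounded, so by \cite{BKMPZ25} no function of this kind can answer the question in the negative.

The goal of this paper is to show that the answer is nevertheless negative. We denote by $\mathcal H^h$ the Hausdorff measure associated with a gauge function $h$.

\begin{thmA}{\bf (Basins with thin boundary)}
Let $h$ be a gauge function with $h(t)/t\to0$ as $t\to0$. Then there is a transcendental entire function $f$ with an attracting fixed point whose immediate basin $U$ satisfies
\[\mathcal H^h(\partial U)=0.\]
\end{thmA}

The condition on $h$ cannot be weakened, because $\partial U$ contains a continuum and therefore has positive length. Choosing $h(t)=t/\log(e/t)$ settles the question.

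\begin{corB}{\bf (Failure of the dichotomy)}
There is a transcendental entire function with an invariant immediate attracting basin $U$ such that $\dim_H\partial U=1$. Its boundary is not a rectifiable curve, and has the same dimension as its harmonic measure.
\end{corB}

The method also reaches the multiply connected components considered in \cite{FJ24,FJ25}.

\begin{propC}{\bf (Infinitely connected basins)}
For $h$ as in Theorem A, there is a transcendental meromorphic function with an infinitely connected immediate attracting basin $U$, not dense in the plane, such that $\mathcal H^h(\partial U)=0$.
\end{propC}

Let us describe the idea. Our basin is roughly a half-plane, and we build its boundary in pieces of unit size. Each piece is modelled on a fractal arc, on which harmonic measure is singular with respect to length. Thus almost all the harmonic measure of the arc lies in finitely many \emph{gaps}, which are cut off by crosscuts of tiny total length. The rest of the arc has so little harmonic measure that a holomorphic function can be large on it, and yet small in most of the basin. We use such a function to send it across a much later piece of the boundary. The gaps are sealed with high powers of conformal maps.

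As a result, each piece of $\partial U$ is covered by strongly contracted copies of $\partial U$, together with Lipschitz copies of later pieces. The later pieces are built afterwards, and can be made thin enough to beat the Lipschitz constants. A linear inequality then forces $\mathcal H^h(\partial U)=0$.

Domains with singular harmonic measure go back to Lavrentiev (see \cite[Chap.~VI]{GM05}), and the use of approximation theory in dynamics to Eremenko and Lyubich \cite{EL87}. The way in which the inverse branches lose length is reminiscent of the irregular systems of Mauldin and Urba\'nski \cite{MU96}. We obtain no control on the growth of $f$, or on the part of the Julia set outside $\partial U$.

\subsection*{Structure of the paper}
Section \ref{sec:prelim} gathers the background on Hausdorff content, conformal maps and approximation. In Section \ref{sec:walls} we build one piece of the boundary and estimate its inverse branches. The pieces are assembled in Section \ref{sec:main}, where Theorem A is proved. Corollary B and Proposition C are deduced in Section \ref{sec:appl}.

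\section{Preliminaries}\label{sec:prelim}

We write $\HH$ for the upper half-plane, $D(a,r)$ for an open disc, and $|E|$ for the Lebesgue measure of $E\subset\RR$. Closures and boundaries are taken in $\Cx$, unless $\infty$ is mentioned explicitly.

\subsection{Hausdorff content}
A \emph{gauge} is a non-decreasing function $h\colon[0,1]\to[0,\infty)$ vanishing only at $0$. We fix one with $h(t)/t\to0$. Replacing it by the larger gauge $t\sup_{0<s\le t}h(s)/s$, we may assume that $h(t)/t$ is non-decreasing, so that
\begin{equation}\label{eq:gauge}
h(at)\le a\,h(t)\qquad\text{for }0\le a\le1.
\end{equation}
Let
\[\mu(E)=\inf\Big\{\sum_i h(\diam E_i)\colon E\subset\bigcup_iE_i,\ \diam E_i\le\tfrac1{10}\Big\}.\]
This set function is countably subadditive, and has the same null sets as $\mathcal H^h$. Segments and rays have open neighbourhoods on which $\mu$ is arbitrarily small.

\begin{lemma}{\bf (Preimages away from critical values)}\label{lem:lip}
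Let $F$ be holomorphic in an open set $N$, let $L\subset N$ be compact, and let $Y$ be a closed set containing no critical value of $F$. Then there are $\delta,C>0$ such that
\[\mu(L\cap f^{-1}(E))\le C\mu(E)\]
whenever $f$ is holomorphic in $N$, $|f-F|\le\delta$ in $N$, and $E$ lies in the $\delta$-neighbourhood of $Y$.
\end{lemma}
\begin{proof}
Cover the compact set $L\cap F^{-1}(Y)$ by finitely many discs $B$, compactly contained in $N$, on each of which $|F'-b_B|\le|b_B|/4$ for some $b_B\ne0$. If $\delta$ is small, these discs cover $L\cap f^{-1}(E)$, and $|f'-b_B|\le|b_B|/2$ on $B$. Hence $|f(z)-f(z')|\ge|b_B||z-z'|/2$ on $B$. So the preimage in $B$ of a set of diameter $t$ is covered by a bounded number of sets of diameter at most $t$.
\end{proof}

\subsection{Boundary behaviour of conformal maps}
We need the following classical results. The hyperbolic distance $\dist_\HH$ has curvature $-1$, and $K$ is an absolute constant.

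\begin{thm}{\bf (Distortion and crosscuts)}\label{thm:classical}
Let $\varphi\colon\HH\to D\subset\Cx$ be conformal. Then the following hold.
\begin{enumerate}[label={\em(\alph*)}]
\item {\em(Koebe)} $|\varphi'(z)|\le e^{3\dist_\HH(z,z')}|\varphi'(z')|$ for $z,z'\in\HH$.
\item {\em(Gehring--Hayman, \cite[Thm.~4.20]{Pom92})} The image of the geodesic joining two points of $\RR$ is at most $K$ times as long as the image of any curve joining them in $\HH$.
\item {\em(\cite[Cor.~4.18]{Pom92})} For $x\in\RR$ and $y>0$, each of the intervals $[x-2y,x-y]$ and $[x+y,x+2y]$ can be joined to $x+iy$ by a curve whose image has length at most $Ky|\varphi'(x+iy)|$.
\item {\em(Wolff, \cite[Prop.~2.2]{Pom92})} If $\varphi$ is bounded near $x\in\RR$, there are arbitrarily small semicircles centred at $x$ with arbitrarily short images.
\item {\em(Plessner, \cite[Thm.~6.13]{Pom92})} At almost every $x\in\RR$, either $\varphi'$ has a finite angular limit, or it takes a dense set of values in every Stolz angle.
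\item {\em(\cite[Sect.~VI.4]{GM05})} If $D$ is a Jordan domain in $\Chat$ and $\varphi$ maps an interval $I$ onto a von Koch arc, then at almost every point of $I$ the function $\varphi'$ has no finite non-zero angular limit.
\end{enumerate}
\end{thm}

Item (f) expresses that almost every point of the snowflake is a twist point. The property is local, by the reflection principle. It holds from either side, because a von Koch arc is the union of two smaller ones pointing to the opposite side.

The \emph{half-disc} over an interval is the closed half-disc in $\overline\HH$ having it as diameter. A \emph{crosscut} of the interval is the image under $\varphi$ of a curve in $\HH$ joining its endpoints.

\begin{lemma}{\bf (Gaps with short crosscuts)}\label{lem:sieve}
Let $D$ be a Jordan domain in $\Chat$, and let $\varphi\colon\HH\to D$ be conformal. Let $I$ be a compact interval such that $\varphi(I)$ lies in a finite union of von Koch arcs in $\partial D$, and let $\Phi\subset\overline\HH$ be a closed set missing the interior of $I$. Then, for every $\eta>0$, the interior of $I$ contains finitely many disjoint closed intervals such that
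\begin{enumerate}[label={\em(\alph*)}]
\item their half-discs miss $\Phi$;
\item they cover $I$ except for a set of measure less than $\eta$;
\item they have crosscuts of total length less than $\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
By items (e), (f) and (a) of Theorem \ref{thm:classical}, we have $\liminf_{y\to0}|\varphi'(x+iy)|=0$ for almost every $x\in I$. By item (c), each such interior point $x$ lies in arbitrarily small intervals $J$ with a crosscut of length less than $\eta|J|/|I|$. The half-disc over $J$ misses $\Phi$ when $J$ is small. We conclude by Vitali's covering theorem.
\end{proof}

\subsection{Approximation by entire functions}

\begin{thm}{\bf (Arakelyan, {\normalfont\cite[Chap.~IV]{Gai87}})}\label{thm:arakelyan}
Let $E\subset\Cx$ be closed, with $\Chat\setminus E$ connected and locally connected at $\infty$. Then every function which is continuous on $E$ and holomorphic in its interior is a uniform limit on $E$ of entire functions.
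\end{thm}

We apply it only when $\Cx\setminus E$ consists of finitely many Jordan domains in $\Chat$, each with $\infty$ on its boundary. The hypothesis then holds.

\section{Walls, gaps and tentacles}\label{sec:walls}

\subsection{The layout}\label{ssec:layout}
Divide the line $\re z=2$ into closed unit segments $\sigma_1,\sigma_2,\dots$ with midpoints $2+ik_n$, where $k_n=0,1,-1,2,-2,\dots$ For $n\ge2$, the segment $\sigma_n$ meets exactly one earlier segment, namely $\sigma_{n'}$ with $n'=\max\{1,n-2\}$. Let $e_n$ be their common endpoint. \emph{When $n=1$, everything that refers to $n'$ or $e_n$ is to be omitted.} Put
\[\rho_n=\{t(2+ik_n)\colon t\ge1\},\qquad Y_n=\sigma_n\cup\rho_n.\]

For $\re w>0$, let $s(w)=2\im w/\re w$, the height at which the ray from $0$ through $w$ meets our line. Let $b_n=4n+30+\frac12$, and let $d_n$ be the unit vector with $\re d_n>0$ and $s(d_n)=b_n$. Define
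\begin{align*}
S_n&=\{0\}\cup\{\re w>0,\ |s(w)-b_n|\le\tfrac18\}, & S_n^R&=S_n\cap\{|w|\ge R\},\\
V&=\bigcup_n\{\re w\ge3,\ |s(w)-b_n|\le\tfrac14\}, & W_n&=\{\re w>0,\ s(w)\ge n+5\}.
\end{align*}
Each $S_n$ is a narrow convex cone, so $S_n^R+S_n\subset S_n^R$. The set $V$ is closed and misses every $Y_n$. It will lie outside the basin.

Fix open neighbourhoods $N_n$ of $Y_n$, contained in the $\frac1{10}$-neighbourhood of $Y_n$, and so thin that:
\begin{enumerate}[label=(N\arabic*)]
\item $N_n$ misses $V$, and misses $\rho_m$ for $m\ne n$;
\item $N_n\cap N_m=\emptyset$ if $\sigma_n\cap\sigma_m=\emptyset$, and in particular if $|n-m|\ge3$;
\item $N_m\cap W_n=\emptyset$ if $m\le n+2$.
\end{enumerate}
The family $\{N_n\}_n$ is locally finite and lies in $\{\re z>1.9\}$.

\begin{defi}{\bf (Wall)}
A \emph{wall} $\Gamma_n\subset N_n$ is obtained by dividing $\sigma_n$ into an even number of equal pieces, and replacing each piece by a von Koch arc pointing to the left.
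\end{defi}

Given walls $\Gamma_1,\dots,\Gamma_n$, the set
\[\Sigma_n=\Gamma_1\cup\dots\cup\Gamma_n\cup\bigcup_{m>n}\sigma_m\]
is a Jordan curve through $\infty$. It has a left side and a right side, and the right side increases with $n$. The ray $\rho_n$ starts on $\Gamma_n$ and runs into the right side.

\subsection{The building block}\label{ssec:block}
Fix walls $\Gamma_1,\dots,\Gamma_n$, a proper subarc $\gamma$ of $\Gamma_{n'}$ ending at $e_n$, and an open set $O\subset N_n$ containing $Y_n\cup\Gamma_n\cup\gamma$. Take a thin collar along the right side of $\gamma\cup\Gamma_n$, and prolong it along $\rho_n$. This gives a closed set $T\subset O$, bounded by a Jordan curve through $\infty$, such that $T\cap\Sigma_n=\gamma\cup\Gamma_n$ and the rest of $T$ lies to the right of $\Sigma_n$. Let $D=\Cx\setminus T$.

\begin{defi}{\bf (Tentacle)}
A \emph{tentacle} is a Jordan domain $\tau\subset T$ bounded by a subarc of $\Gamma_n$ missing its endpoints, called the \emph{mouth}, and by two disjoint curves, called the \emph{sides}, which go from the ends of the mouth to $\infty$ through the interior of $T$.
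\end{defi}

Given finitely many tentacles $\tau_j$ with disjoint closures, let $D^*$ be the union of $D$, the tentacles and their open mouths. This is a simply connected domain, and its Riemann maps are continuous on $\overline{D^*}$. The \emph{barrier} $B$ consists of $\Gamma_n$ without the open mouths, together with the sides of the tentacles.

\begin{prop}{\bf (The building block)}\label{prop:block}
Let $R,\varepsilon,\kappa>0$, and put $P=S_n\cap\overline{D(0,2R)}$. Then there are finitely many tentacles $\tau_j$ with disjoint closures, an entire function $g$, and $c\in(0,1)$ with the following properties.

For each $j$ there are a conformal map $\lambda_j\colon D^*\to\HH$, sending the end of $\tau_j$ to $\infty$, and a function $\zeta_j=p_j\lambda_j^{\beta_j}$, with $|p_j|=1$ and $\beta_j\ge8$, whose boundary values lie on the rays spanned by $d_n$ and $d_{n'}$. Write $Q_j=\{z\in\overline{D^*}\colon|\lambda_j(z)|\ge1-c\}$. Then the following hold.
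\begin{enumerate}[label={\em(\alph*)}]
\item $|g|\le\varepsilon$ on $\Cx\setminus O$ and on $\Gamma_{n'}\setminus\gamma$.
\item The sets $Q_j$ are disjoint, lie in $O$, and miss $Y_m$ for $m>n$. We have $\dist(g-\zeta_j,P)\le\varepsilon$ on $Q_j$, and $\dist(g,P)\le\varepsilon$ on $\overline{D^*}\setminus\bigcup_jQ_j$.
\item On $B$, the function $g$ is within $\varepsilon$ of $S_n^R\cup S_{n'}^R$. On the part of $\Gamma_n$ near an endpoint other than $e_n$, it is within $\varepsilon$ of $S_n^R$. On $\gamma$, it is within $\varepsilon$ of $S_{n'}$.
\item The geodesics $\{|\lambda_j|=1\}$ have total Euclidean length at most $\kappa$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\alpha\in(0,1)$ so small that $d_ny\in S_n$ whenever $|\arg y|\le\alpha\pi/2$.

\smallskip\noindent{\em Step 1: the gaps.} Let $\psi_0\colon D\to\HH$ be conformal with $\psi_0(\infty)=\infty$. Put $I=\psi_0(\Gamma_n)$, and consider the closed sets
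\[\Phi=\psi_0\big((\Cx\setminus O)\cup\overline{\Sigma_n\setminus(\gamma\cup\Gamma_n)}\big),\qquad\Phi'=\psi_0\big((\Cx\setminus O)\cup\Gamma_{n'}\big).\]
The set $\Phi$ meets the interval $\psi_0(\gamma\cup\Gamma_n)$ only at its endpoints. By Theorem \ref{thm:classical}(d), this interval contains a closed interval $I_0$, centred at $\psi_0(e_n)$, whose half-disc misses $\Phi$ and which has a crosscut of length less than $\kappa/(2K)$. (For $n=1$ there is no $I_0$.)

The interval $I'=\overline{I\setminus I_0}$ is at distance greater than some $\delta>0$ from $\Phi'$. Apply Lemma \ref{lem:sieve} to $I'$ and $\Phi$. We obtain intervals $I_1,\dots,I_q$, with crosscuts of total length less than $\kappa/(2K)$, such that $E=\overline{I'\setminus\bigcup_{j\ge1}I_j}$ satisfies
\begin{equation}\label{eq:E}
2R\,(2|E|/\delta)^\alpha<\varepsilon/4,\qquad\dist(E,\Phi')>\delta.
\end{equation}
We call the intervals $I_j$, $j\ge0$, the \emph{gaps}.

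\smallskip\noindent{\em Step 2: the tentacles.} Choose a point $x_j$ in the interior of each $I_j\cap I$, and attach tentacles $\tau_j$ with short mouths around the points $\psi_0^{-1}(x_j)$. Let $\psi\colon D^*\to\HH$ be the conformal map for which $\chi=\psi\circ\psi_0^{-1}$ satisfies $\chi(z)=z+O(1/z)$ at $\infty$. By reflection, $\chi$ is univalent outside the intervals corresponding to the mouths. As the mouths shrink, these maps form a normal family. Any limit is univalent outside a finite set, and hence is the identity. So $\chi\to\mathrm{id}$ uniformly away from the points $x_j$.

From now on we identify $D^*$ with $\HH$ through $\psi$. We keep the names $I,I_j,E,\Phi,\Phi'$ for the corresponding sets, intervals being determined by their endpoints. If the mouths are short enough, \eqref{eq:E} still holds, and the half-discs over the gaps still miss $\Phi$. The end of $\tau_j$ is an interior point $t_j$ of $I_j$, and $B=I\setminus\{t_j\}_j$.

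Let $\lambda_j$ be the automorphism of $\HH$ sending $t_j$ to $\infty$ and the endpoints of $I_j$ to $\pm1$. The half-disc over $I_j$ is $\{|\lambda_j|\ge1\}$. The crosscuts of Step 1 lie in $D^*$, so Theorem \ref{thm:classical}(b) gives (d). Fix $c$ so small that the sets $Q_j$ are disjoint and miss $\Phi$, and that $Q_j$ misses $\gamma$ for $j\ge1$. By (N1), they also miss $Y_m$ for $m>n$.

\smallskip\noindent{\em Step 3: the model.} Write $E$ as a disjoint union of intervals $[y_k-r_k,y_k+r_k]$, and put
\[v(z)=\sum_k\frac{4ir_k}{z-y_k+ir_k},\qquad u=2R\,d_n\frac{v^\alpha}{1+v^\alpha}.\]
We have $\re v>0$ on $\overline\HH$, $\re v\ge2$ on $E$, and $|v(z)|\le2|E|/\dist(z,E)$. It follows that $u$ takes values in $P$, that $|u|\ge R$ on a neighbourhood of $E$, and that $|u|<\varepsilon/4$ on $\Phi'$.

Let $M\ge8$ be a large even integer. For $j\ge1$ put $\zeta_j=d_n\lambda_j^M$, whose boundary values are non-negative multiples of $d_n$. The point $t_0$ divides $Q_0\cap\RR$ into an \emph{old side}, which contains $e_n$, and a \emph{new side}. The function $\lambda_0$ is positive on one of them and negative on the other. So we can choose $p_0\in\{d_n,d_{n'}\}$ and $\beta_0\in[M,M+2)$ such that $\zeta_0=p_0\lambda_0^{\beta_0}$ has direction $d_{n'}$ on the old side and $d_n$ on the new side. Put
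\[G=u+\sum_j\zeta_j.\]

\smallskip\noindent{\em Step 4: the estimates.} For large $M$, the terms $\zeta_j(z)$ with $z\notin Q_j$ have total modulus less than $\varepsilon/4$. This gives (a) and (b) for $G$, with $\varepsilon/2$ in place of $\varepsilon$. We check (c) in the same way, disregarding these terms.
\begin{itemize}
\item Let $x\in B$ lie outside the old side. Then $u(x)$ and the remaining term $\zeta_j(x)$, if any, lie in $S_n$. If $x$ is near $E$, then $|u(x)|\ge R$. Otherwise $x$ lies in some $I_j$ with $|\lambda_j(x)|\ge1+c'$, where $c'>0$ does not depend on $M$, and so $|\zeta_j(x)|\ge R$ for large $M$. In both cases the sum lies in $S_n^R$. This covers the points near the endpoints of $\Gamma_n$ other than $e_n$.
\item Let $x\in B$ lie on the old side, that is, between $e_n$ and $t_0$. Again $|\lambda_0(x)|\ge1+c'$. Since $\zeta_0(x)$ has direction $d_{n'}$ and $|u|\le2R$, the sum lies in $S_{n'}^R$ for large $M$.
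\item Let $x\in\gamma$. Then $|u(x)|<\varepsilon/4$, and $\zeta_0(x)\in S_{n'}$ if $x\in Q_0$.
\end{itemize}
Finally, as a function in the plane, $G$ is continuous on $\overline{D^*}$ and holomorphic inside, because the poles $t_j$ correspond to the point $\infty$. Theorem \ref{thm:arakelyan} provides an entire function $g$ with $|g-G|\le\varepsilon/2$ on $\overline{D^*}$.
\end{proof}

\subsection{Inverse branches through a gap}\label{ssec:branches}
Fix $n$ and positive numbers $R_n$ and $R_{n'}$. Put $P_k=S_k\cap\overline{D(0,2R_k)}$ and
\[\mathcal P_n=P_n+P_{n'}+\overline{D(0,\tfrac1{10})},\qquad\Omega_w=\{w'-p\colon|w'-w|\le\tfrac15,\ p\in\mathcal P_n\}.\]
These sets are compact and convex. In this subsection, $C$ denotes constants that depend only on $n$, $R_n$ and $R_{n'}$.

\begin{lemma}{\bf (Admissible targets)}\label{lem:targets}
There is a radius $r_n$, depending only on $n$, $R_n$ and $R_{n'}$, with the following property. Let $K_n=W_n\cap\overline{D(0,r_n)}$, and suppose that $\re w\ge1.9$ and $w\notin V\cup K_n$. Then every $\xi\in\Omega_w$ satisfies $|\xi|\ge\max\{1,|w|/C\}$, and makes an angle of at least $1/C$ with both $d_n$ and $d_{n'}$.
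\end{lemma}
\begin{proof}
If $|w|$ is large, the condition $w\notin V$ keeps the direction of $w$ away from $d_n$ and $d_{n'}$. Since $|\xi-w|\le C$, the claim holds for $|w|>r_n$, with $r_n$ large.

Suppose that $|w|\le r_n$, so that $w\notin W_n$. Consider the real linear form
\[\ell(z)=\re z-\frac{\im z}{2n+10},\]
which has norm less than $1.01$. On $S_n$ and $S_{n'}$ we have $s>4(n+5)$. Hence $\ell\le0$ on $P_n+P_{n'}$, and $\ell(d_n)$ and $\ell(d_{n'})$ are negative. On the other hand, $s(w)<n+5$ gives $\ell(w)>\frac34\re w>1.4$. Therefore $\ell(\xi)>1.4-0.3\cdot1.01>1.09$, and the claim follows.
\end{proof}

The point of the next lemma is that $C_n^*$ depends neither on the gaps nor on the exponent $\beta$.

\begin{lemma}{\bf (Inverse branches are short)}\label{lem:branches}
Let $\lambda$, $\zeta=p\lambda^\beta$ and $Q$ be one of the triples $\lambda_j,\zeta_j,Q_j$ of Proposition \ref{prop:block}, and let $l$ be the length of the geodesic $\{|\lambda|=1\}$. Let $f$ be holomorphic near $Q$, with $f-\zeta\in\mathcal P_n$ on $Q$, and let $w$ be as in Lemma \ref{lem:targets}.

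Then there are finitely many holomorphic maps $F_k\colon D(w,\frac15)\to Q$ such that every $z\in Q$ with $f(z)\in D(w,\frac15)$ equals $F_k(f(z))$ for some $k$, and
\[\sum_k\ \sup\big\{|F_k'(w')|\colon|w'-w|\le\tfrac1{10}\big\}\le C_n^*\,l.\]
Here $C_n^*$ depends only on $n$, $R_n$ and $R_{n'}$.
\end{lemma}
\begin{proof}
We use $\lambda$ as a coordinate, and write $\varphi\colon\HH\to D^*$ for its inverse and $H=f-\zeta$. If $z\in Q$ and $f(z)\in D(w,\frac15)$, then $\zeta(z)\in\Omega_w$. This convex set lies in $\{|\xi|\ge1\}$ and misses the rays containing the boundary values of $\zeta$. So $\zeta^{-1}(\Omega_w)$ consists of finitely many compact \emph{cells} $\Pi_k\subset\{\lambda\in\HH\colon|\lambda|\ge1\}$, each the image of $\Omega_w$ under a branch $Z_k$ of $\zeta^{-1}$.

For $w'\in D(w,\frac15)$, the map $\lambda\mapsto Z_k(w'-H(\lambda))$ sends the simply connected domain $\{\lambda\in\HH\colon|\lambda|>1-c\}$ holomorphically into its compact subset $\Pi_k$. By the Schwarz--Pick lemma it has a unique fixed point. This point is the limit of the iterates, and so depends holomorphically on $w'$. Let $F_k(w')$ be its image under $\varphi$. These maps account for all the solutions of $f(z)=w'$ in $Q$. By Cauchy's estimate, it is enough to show that
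\[\sum_k\diam\varphi(\Pi_k)\le Cl.\]

By Lemma \ref{lem:targets}, a branch of the logarithm maps $\Omega_w$ to a set of diameter at most $C/|w|$. Hence $\Pi_k$ lies in a rectangle $\Pi_k'$, in the coordinates $(\log|\lambda|,\arg\lambda)$, with sides at most $C/(\beta|w|)$, and on which
\[0\le\log|\lambda|\le\frac{\log|w|+C}{\beta},\qquad\sin(\arg\lambda)\ge\frac1{C\beta}.\]
Choose points $u_k$ on the unit semicircle, spaced by the angle $2\pi/\beta$, such that $\arg u_k$ occurs in $\Pi_k'$. For $\lambda=re^{i\theta}\in\Pi_k'$ we have $\dist_\HH(e^{i\theta},u_k)\le C$, and
\[\cosh\dist_\HH(re^{i\theta},e^{i\theta})=1+\frac{(r-1)^2}{2r\sin^2\theta}\le1+\frac{r\log^2r}{2\sin^2\theta}\le C|w|^{1/\beta}(1+\log|w|)^2.\]
Theorem \ref{thm:classical}(a) now gives $|\varphi'|\le C|w|^{3/\beta}(1+\log|w|)^6|\varphi'(u_k)|$ on $\Pi_k'$. Any two points of $\Pi_k'$ are joined in $\Pi_k'$ by a path of length at most $C|w|^{1/\beta}/(\beta|w|)$. Since $\beta\ge8$, we obtain
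\[\diam\varphi(\Pi_k)\le C|w|^{4/\beta-1}(1+\log|w|)^6\,\frac{|\varphi'(u_k)|}{\beta}\le C\,\frac{|\varphi'(u_k)|}{\beta}.\]
For a suitable $C$, the arcs of the unit semicircle of length $1/(C\beta)$ centred at the points $u_k$ are disjoint and have bounded hyperbolic length. Applying Theorem \ref{thm:classical}(a) on these arcs gives $\sum_k|\varphi'(u_k)|/\beta\le Cl$, as desired.
\end{proof}

\section{The entire function and its basin}\label{sec:main}

\subsection{The inductive construction}\label{ssec:induction}
At stage $n$ we construct an open set $O_n$, a wall $\Gamma_n$, tentacles, an entire function $g_n$, and a compact set $L_n\subset N_n$. We shall ensure that $g_1+\dots+g_n$ has no critical value on $\bigcup_mY_m$. Assume that the earlier stages are complete, and make the following choices in order.

\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item {\em The weight.} Apply Lemma \ref{lem:lip} with
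\[F=g_1+\dots+g_{n-1},\quad N=\bigcup_{k\le n-3}N_k,\quad L=\bigcup_{k\le n-3}L_k,\quad Y=Y_n,\]
and call the resulting constants $\delta_n$ and $C_n$. For $n\le3$, take $\delta_n=C_n=1$. Put
\[a_n=1+2^{n+2}C_n\sum_{k<n}a_k,\qquad\kappa_n=\frac{2^{-n-2}}{a_n},\qquad\varepsilon_n=2^{-n}\min\{\tfrac1{40},\delta_1,\dots,\delta_n\}.\]

\item {\em The neighbourhood.} Choose an open neighbourhood $O_n$ of $Y_n$, contained in the $\delta_n$-neighbourhood of $Y_n$, such that $\overline{O_n}\subset N_n$ and
\begin{equation}\label{eq:thin}
\mu(O_n)\le2^{-n}/a_n.
\end{equation}
We also ask that $O_n$ miss the sets $Q_j$ and the closures of the tentacles of stage $n'$, and that
\begin{equation}\label{eq:background}
\dist(g_{n'},P_{n'})\le2\varepsilon_{n'}\quad\text{on }O_n.
\end{equation}
This is possible by continuity and Proposition \ref{prop:block}(b), since $Y_n$ meets the set $T$ of stage $n'$ only at $e_n$.

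\item {\em The wall.} Choose a wall $\Gamma_n\subset O_n$. Choose a proper subarc $\gamma_n\subset O_n$ of $\Gamma_{n'}$ ending at $e_n$, so short that $g_{n'}$ is within $\varepsilon_{n'}$ of $S_{n'}^{R_{n'}}$ on it. This is possible by Proposition \ref{prop:block}(c).

\item {\em The height.} Choose $R_n$ so large that
\begin{equation}\label{eq:height}
\big(S_n^{R_n}\cup S_{n'}^{R_n}\big)+\overline{D(0,2R_{n'}+1)}\subset V,
\end{equation}
where $R_{n'}$ is read as $0$ if $n=1$. This determines $\mathcal P_n$, $r_n$, $K_n$ and $C_n^*$ as in Section \ref{ssec:branches}.

\item {\em The function.} Apply Proposition \ref{prop:block} with $O=O_n$, $\gamma=\gamma_n$, $R=R_n$, $\varepsilon=\varepsilon_n/2$ and $\kappa=\kappa_n/C_n^*$. Denote the resulting sets by $T_n$, $D_n^*$ and $B_n$. Let $g_n$ be the resulting function plus a constant of modulus less than $\varepsilon_n/2$, so that the conclusions of the proposition hold with $\varepsilon_n$. Critical values form a countable set, and $\bigcup_mY_m$ has zero area. So we can choose the constant such that $g_1+\dots+g_n$ has no critical value on $\bigcup_mY_m$.

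\item {\em The compact set.} Let $L_n$ consist of the points of $\overline{O_n}$ with $\re z\le2$, together with the points in the closures of the tentacles of stage $n$ at which $|g_n|\le r_n+2R_{n'}+1$. It is compact, since $g_n\to\infty$ at the end of each tentacle.
\end{enumerate}

We have $|g_n|\le\varepsilon_n$ outside $O_n$, the family $\{O_n\}_n$ is locally finite, and $\sum_n\varepsilon_n\le\frac1{40}$. Therefore
\[f=\sum_{n\ge1}g_n\]
is entire, and
\begin{equation}\label{eq:small}
|f|\le\tfrac1{40}\quad\text{outside }\bigcup_nO_n.
\end{equation}
In particular, $f$ maps $\overline\DD$ into $\DD$. So it has an attracting fixed point, whose immediate basin $U$ contains $\DD$. Note also that, by (N2), the only earlier set $O_k$ that can meet $O_n$ is $O_{n'}$.

\subsection{Confining the basin}
Let $A_0$ be the left side of the Jordan curve $\bigcup_n\Gamma_n$. Let $A$ be the union of $A_0$ with all the tentacles and their open mouths. Then $A$ is open and contains $\DD$, and $\partial A\subset\bigcup_nB_n$. Moreover, $\overline A\subset\{\re z\le2\}\cup\bigcup_nN_n$ is disjoint from $V$.

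\begin{lemma}{\bf (The basin does not cross the barriers)}\label{lem:confine}
We have $f(\partial A)\subset V$ and $U\subset A$. In particular, $f$ is transcendental.
\end{lemma}
\begin{proof}
Let $z\in B_n$. Then $g_n(z)$ is within $\varepsilon_n$ of $S_n^{R_n}\cup S_{n'}^{R_n}$, and $|g_{n'}(z)|\le2R_{n'}+2\varepsilon_{n'}$ by \eqref{eq:background}. Every other term satisfies $|g_m(z)|\le\varepsilon_m$, unless $m'=n$ and $z\in\gamma_m$. Indeed, if $m'=n$, then $O_m$ misses the tentacles of stage $n$, and Proposition \ref{prop:block}(a) applies on $\Gamma_n\setminus\gamma_m$.

In the exceptional case, $g_n(z)$ is within $\varepsilon_n$ of $S_n^{R_n}$ by the choice of $\gamma_m$, and $g_m(z)$ is within $\varepsilon_m$ of $S_n$. Since $S_n^{R_n}+S_n\subset S_n^{R_n}$, in all cases \eqref{eq:height} gives $f(z)\in V$.

Let $U_k$ be the component of $f^{-k}(\DD)$ containing $\DD$, so that $U=\bigcup_kU_k$ and $U_0\subset A$. If $U_k\subset A$, then $f(U_{k+1})\subset A$. Hence the connected set $U_{k+1}$ misses $\partial A$, and lies in $A$.

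Finally, $f$ takes values in $V$ and is bounded on a half-plane, so it is not a polynomial.
\end{proof}

\subsection{The content of the boundary}
Let $X=\partial U$. Then $f(X)\subset X\subset\overline A$, and $X\subset\bigcup_nO_n$ by \eqref{eq:small}. Thus every $w\in X$ satisfies $\re w>1.9$ and $w\notin V$. We divide $X$ into the pieces
\[X_n=(X\cap O_n)\setminus\bigcup_{m>n}O_m,\qquad\text{and put}\quad x_n=\mu(X_n).\]

\begin{prop}{\bf (The linear inequality)}\label{prop:ineq}
For every $n\ge1$,
\[x_n\le\kappa_n\,\mu(X)+\sum_{m\ge n+3}C_mx_m.\]
\end{prop}
\begin{proof}
The set $O_n$ misses the closures of the earlier tentacles, and the closures of the later ones lie in later sets $O_m$. So each point of $X_n$ lies in $\overline{A_0}$ or in the closure of a tentacle of stage $n$. As $A_0\cap T_n=\emptyset$, this gives $X_n\subset\overline{D_n^*}$.

Let $Q_j$ and $\zeta_j$ be those of stage $n$. No later set $O_m$ meets $Q_j$, $X_n$ or the closures of the tentacles of stage $n$. Hence Proposition \ref{prop:block}(b) and \eqref{eq:background} give
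\begin{equation}\label{eq:H}
f-\zeta_j\in\mathcal P_n\ \text{ on }Q_j,\qquad f\in\mathcal P_n\ \text{ on }X_n\setminus\bigcup_jQ_j.
\end{equation}
We split $X_n$ into $X_n'=X_n\setminus f^{-1}(K_n)$ and $X_n''=X_n\cap f^{-1}(K_n)$.

First, let $z\in X_n'$ and $w=f(z)$. By Lemma \ref{lem:targets} we have $0\notin\Omega_w$, and so $w\notin\mathcal P_n$. By \eqref{eq:H}, the point $z$ lies in some $Q_j$. Now let $E\subset X\setminus K_n$ be non-empty, of diameter $t\le\frac1{10}$, and apply Lemma \ref{lem:branches} to each $Q_j$ at a point of $E$. By Proposition \ref{prop:block}(d), the set $X_n'\cap f^{-1}(E)$ is covered by sets of diameters at most $\theta_kt$, where $\sum_k\theta_k\le\kappa_n<1$. By \eqref{eq:gauge}, $\sum_kh(\theta_kt)\le\kappa_nh(t)$. Summing over a cover of $X\setminus K_n$, we get
\[\mu(X_n')\le\kappa_n\,\mu(X).\]

Second, let $z\in X_n''$. Either $\re z\le2$, or $z$ lies in the closure of a tentacle of stage $n$, where $|f-g_n|\le2R_{n'}+1$. In both cases $z\in L_n$. Moreover, $f(z)\in X_m\cap W_n$ for some $m$, and (N3) forces $m\ge n+3$. On $\bigcup_{k\le m-3}N_k$, property (N2) gives
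\[|f-(g_1+\dots+g_{m-1})|\le\sum_{k\ge m}\varepsilon_k\le\delta_m.\]
Also, $X_m$ lies in the $\delta_m$-neighbourhood of $Y_m$. By the choice of $C_m$, we have $\mu(L_n\cap f^{-1}(X_m))\le C_mx_m$. Hence $\mu(X_n'')\le\sum_{m\ge n+3}C_mx_m$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $\mathcal S=\sum_na_nx_n$. This sum is finite by \eqref{eq:thin}, and $\mu(X)\le\mathcal S$ because $a_n\ge1$. Multiply the inequality of Proposition \ref{prop:ineq} by $a_n$ and sum over $n$. By the choice of the weights,
\[\mathcal S\le\mathcal S\sum_n2^{-n-2}+\sum_mC_m\Big(\sum_{n<m}a_n\Big)x_m\le\frac{\mathcal S}4+\sum_m2^{-m-2}a_mx_m\le\frac38\,\mathcal S.\]
Therefore $\mathcal S=0$. So $\mu(\partial U)=0$, that is, $\mathcal H^h(\partial U)=0$.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Failure of the dichotomy}

\begin{proof}[Proof of Corollary B]
Apply Theorem A with $h(t)=t/\log(e/t)$. For each $s>1$ we have $t^s=o(h(t))$, so $\dim_H\partial U\le1$. The boundary separates $\DD$ from $V$, so it contains a non-degenerate continuum, and its dimension is exactly one.

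The boundary of an attracting basin of a transcendental entire function is never a rectifiable curve \cite{BKMPZ25}. Finally, $U$ is simply connected by the maximum principle, so its harmonic measure has dimension one by Makarov's theorem \cite{Mak85}.
\end{proof}

\subsection{An infinitely connected basin}

\begin{proof}[Proof of Proposition C]
Repeat the construction with one change. At stage $n$, before choosing the additive constant, add to $g_n$ the term $\eta_n/(z+3n)$. Let $\Delta_n=D(-3n,\sqrt{\eta_n})$. We take $\eta_n>0$ so small that
\[\sqrt{\eta_n}\le\varepsilon_n/4,\qquad10\eta_n\le\kappa_n,\qquad\mu(\Delta_n)\le2^{-n}/a_n,\]
and we take the additive constant of modulus less than $\varepsilon_n/4$. Outside the discs $\Delta_n$, all the estimates on the functions $g_n$ remain valid. So does Lemma \ref{lem:confine}, and thus $U$ misses $V$.

The connected set $\{\re z<1\}\setminus\bigcup_n\overline{\Delta_n}$ is mapped into $\DD$, and so lies in $U$. It surrounds each of the poles $-3n$, which do not belong to $U$. Hence $U$ is infinitely connected.

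Now $X=\partial U$ has the additional pieces $X\cap\Delta_n$, and $f$ maps $X$ without the poles into $X$. The poles form a null set. The new pieces miss every $K_m$. Lemmas \ref{lem:targets} and \ref{lem:branches} also hold at their points $w$, since $\re\xi\le-1$ for $\xi\in\Omega_w$. So the pieces $X_n$ satisfy the same estimate as before, with the new $\mu(X)$.

On $\Delta_n$ we have $f=\eta_n/(z+3n)+H$ with $|H|\le\frac1{10}$. Let $w\in X$ and $w'\in D(w,\frac15)$, so that $|w'-H|>1$. The map $z\mapsto-3n+\eta_n/(w'-H(z))$ sends $\Delta_n$ into $\overline{D(-3n,\eta_n)}$, and so has a unique fixed point. Thus $f|_{\Delta_n}$ has a single inverse branch on $D(w,\frac15)$. By Cauchy's estimate, its derivative is at most $10\eta_n$ on $\overline{D(w,\frac1{10})}$. It follows that $\mu(X\cap\Delta_n)\le\kappa_n\mu(X)$.

Put $\mathcal S=\sum_na_n\big(x_n+\mu(X\cap\Delta_n)\big)$, which is finite. The computation in the proof of Theorem A now gives $\mathcal S\le\frac58\mathcal S$. Hence $\mathcal H^h(\partial U)=0$.
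\end{proof}

\end{document}
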